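\documentclass[reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{nothing*}[theorem]{}
\newtheorem{example}[theorem]{Example}
\def\g{{\mathfrak g}}
\def\lv{{\mathfrak l}}
\def\n{{\mathfrak n}}
\def\ct{{\mathfrak t}}
\def\Z{{\mathbb Z}}
\def\Fp{{\mathbb F}_p}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Representation growth and limits of Cartan subalgebras]{Representation Growth and\\ Limits of Cartan Subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple group of rank $r$ and Coxeter number $h$ over a $p$-adic field, and let $\alpha$ be the abscissa of convergence of the representation zeta function of a compact open subgroup. We show that: (a) $\alpha=2/h$ if $h\leqslant 7$; (b) for split $G$, this equality holds only if $h\leqslant 7$; (c) $\alpha=10/37$ in type ${\sf B}_4$. We deduce that arithmetic groups with $h\leqslant 7$ and finite congruence kernel have representation growth of degree $2(r+1)/rh$. In particular, the degree is $4/9$ for ${\rm Sp}_6(\Z)$ and ${\rm Spin}_7(\Z)$, and $5/12$ for ${\rm Spin}_8(\Z)$.
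\end{abstract}

\maketitle

\section{\bf Introduction}

\begin{nothing*}
The representation zeta function of a group $\Gamma$ is
$$\zeta_\Gamma(s):=\sum_\chi \chi(1)^{-s},$$
where $\chi$ runs over the characters of its finite-dimensional irreducible complex representations (continuous ones if $\Gamma$ is profinite). Its abscissa of convergence $\alpha(\Gamma)$ is the degree of polynomial growth of the number of these representations.

Let $F$ be a finite extension of ${\mathbb Q}_p$ and let $G$ be a connected absolutely almost simple $F$-group of absolute rank $r$, with $N$ positive roots and Coxeter number $h=2N/r$. All compact open subgroups $K\subseteq G(F)$ have the same abscissa. Larsen and Lubotzky \cite{LL} showed that the complex group of the same type has abscissa $2/h$, and that
\begin{equation}\label{LL}
\alpha(K)\geqslant 2/h.
\end{equation}
They proved that equality holds for anisotropic $G$, but that $\alpha(K)\geqslant 1/15$ for isotropic $G$. So equality fails for isotropic groups of large rank. They left open the computation of $\alpha(K)$ in the isotropic case.

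Explicit formulas for zeta functions give equality in \eqref{LL} for ${\rm SL}_2$ \cite{J}, in type ${\sf A}_2$ \cite{AKOV1}, and for ${\rm SL}_4$ \cite{Z}. Upper bounds independent of the rank are due to Aizenbud and Avni \cite{AA} and were improved for ${\rm SL}_n$ by Budur \cite{Bu}.
\end{nothing*}

\begin{nothing*}
We determine the split groups for which \eqref{LL} is an equality. There is no restriction on $p$.

\begin{theorem}\label{main}\
\begin{enumerate}
\item[\rm(i)] If $h\leqslant 7$, then $\alpha(K)=2/h$.
\item[\rm(ii)] If $h\geqslant 8$ and $G$ is split, then $\alpha(K)>2/h$.
\end{enumerate}
\end{theorem}

The method also gives an exact value beyond this threshold.

\begin{theorem}\label{B4}
If $G$ is of type ${\sf B}_4$, then $\alpha(K)=10/37$.
\end{theorem}

For the other types with $h\geqslant 8$ we obtain only lower bounds.
\end{nothing*}

\begin{nothing*}
Now let $\Gamma$ be the group of $S$-integral points of a simply connected absolutely almost simple group over a number field, and assume that its congruence kernel is finite. Avni, Klopsch, Onn and Voll \cite[Theorem 1.1]{AKOV2} proved that $\alpha(\Gamma)$ is a constant $\alpha_\Phi$ depending only on the absolute root system $\Phi$. They posed the problem of finding these constants, the known values being $\alpha_{{\sf A}_1}=2$ \cite{LL} and $\alpha_{{\sf A}_2}=1$ \cite{AKOV1}.

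\begin{theorem}\label{arith}
If $h\leqslant 7$, then $\alpha_\Phi=(r+1)/N$.
\end{theorem}

\begin{example}
The types with $h\leqslant 7$ and the resulting values are:
$$
\begin{array}{c|ccccc}
\Phi&{\sf A}_r\ (r\leqslant 6)&{\sf B}_2&{\sf G}_2&{\sf B}_3,\ {\sf C}_3&{\sf D}_4\\ \hline
\alpha(K)&2/(r+1)&1/2&1/3&1/3&1/3\\
\alpha_\Phi&2/r&3/4&1/2&4/9&5/12
\end{array}
$$
\end{example}
\end{nothing*}

\begin{nothing*}
In Section 2 we bound $\alpha(K)$ by means of an integral involving the Pl\"ucker height of a Cartan subalgebra. If this integral diverges, the construction of Patterson and Sullivan \cite{Pa}, \cite{Su} gives a finite measure on the limits of Cartan subalgebras. In Section 3 we show that such a measure forces an inequality between weights in the centralizer of a nilpotent element $x$ of a Levi subalgebra. In Section 4 we show that this inequality cannot hold. The passage to Levi factors of small rank, followed by computation of the ranks of the operators $\ad y$ on the centralizer of $x$, is a technique used by Popov \cite{Po} for the irregular locus of the commuting variety.
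\end{nothing*}

\begin{nothing*}{\it Notation.}

$\pi$ is a uniformizer of $F$, $q$ is the order of the residue field, and $|\pi|=q^{-1}$.

$\g$ is the Lie algebra of $G$ over $F$, $m:=\dim\g=2N+r$, and $\langle\ ,\,\rangle$ is the Killing form. The centralizer of $x$ is $\g_x$. As $\alpha(K)$ depends only on $\g$, we take $G$ adjoint in Sections 2--5.

$\Lambda\subset\g$ is a lattice over the integers of $F$ with $[\Lambda,\Lambda]\subseteq\Lambda$. It defines a norm $\|\cdot\|$ on every tensor space, and a Haar measure with $\vol\Lambda=1$.

$A\ll B$ means $A\leqslant cB$ for a constant $c>0$, and $A\asymp B$ means $A\ll B\ll A$.

$\sigma:=(r+1)/N$.

$h'$ is the largest Coxeter number of a simple factor of a proper Levi subalgebra of $\g\otimes\overline F$ (with $h'=1$ if $r=1$). It equals $r$ for ${\sf A}_r$; $2$ for ${\sf B}_2$, ${\sf G}_2$; $4$ for ${\sf B}_3$, ${\sf C}_3$, ${\sf D}_4$; and $6$ for ${\sf B}_4$. Hence
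\begin{equation}\label{hprime}
\sigma\leqslant 2/h'\quad\text{if } h\leqslant 7.
\end{equation}
\end{nothing*}

\section{\bf The integral \boldmath$I(\beta)$}

\begin{nothing*}
For $z\in\g$, put
$$J(z):=[\Lambda:\{y\in\Lambda\mid [z,y]\in\Lambda\}]=\max_{k\geqslant0}\|{\textstyle\bigwedge^k}\ad z\|.$$
This function is constant on cosets of $\Lambda$, and $J(z)\gg\|z\|$.

\begin{lemma}\label{orbit}
$\alpha(K)$ is the infimum of the $s$ for which $\int_\g J(z)^{-1-s/2}dz<\infty$.
\end{lemma}

\noindent{\it Proof.} We may take $K=\exp(p^c\Lambda)$ with $c$ large. By the orbit method \cite{Ho}, \cite{J}, the irreducible characters of $K$ correspond to the orbits $\mathcal O$ in the Pontryagin dual of $p^c\Lambda$ and have degrees $|\mathcal O|^{1/2}$. The Killing form identifies this dual with $\g/\Lambda'$ for a lattice $\Lambda'$. The size of the orbit of $z$ is the index of $\{y\in p^c\Lambda\mid [z,y]\in\Lambda'\}$ in $p^c\Lambda$, which is $\asymp J(z)$.\quad$\square$
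\end{nothing*}

\begin{nothing*}
For an $r$-dimensional subspace $S\subseteq\g$, choose $0\neq v\in\bigwedge^rS$ and put
$$H(S):=\|v\|/|\langle v,v\rangle|^{1/2}\in(0,\infty].$$
Then $H\gg1$. For regular semisimple $z$, put $H(z):=H(\g_z)$ and $D(z):=\det(\ad z|_{\g/\g_z})$. If $v'$ spans $\bigwedge^{2N}\g_z^\perp$, then $\bigwedge^{2N}\ad z$ is the operator $D(z)\langle\,\cdot\,,v'\rangle v'/\langle v',v'\rangle$. Since $v'$ is Hodge dual to a generator of $\bigwedge^r\g_z$, we get
\begin{equation}\label{JDH}
J(z)\geqslant\|{\textstyle\bigwedge^{2N}}\ad z\|\asymp|D(z)|\,H(z)^2.
\end{equation}

Let $\rho(z)$ be the spectral radius of $\ad z$, and let $\Omega$ be the set of regular semisimple $z$ with $1\leqslant\rho(z)<q$. Fix real numbers
\begin{equation}\label{param}
0<a<2/h',\qquad 0\leqslant\kappa\leqslant aN-r.
\end{equation}
The measure $d\nu:=|D(z)|^{-1-a/2}dz$ on $\Omega$ is $G(F)$-invariant. Put
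$$I(\beta):=\int_\Omega H(z)^{-\beta}\|z\|^{-\kappa}d\nu.$$

\begin{lemma}\label{open}
The sets $\{z\in\Omega\mid H(z)\leqslant R\}$ have finite $\nu$-measure. The set of $\beta$ with $I(\beta)<\infty$ is an interval $(\beta_0,\infty)$, where $-\infty\leqslant\beta_0<\infty$.
\end{lemma}

\noindent{\it Proof.} By Weyl's integration formula, the measure in question is a finite linear combination of products
$$\int_{\ct\cap\Omega}|D(z)|^{-a/2}dz\cdot\vol\{g\in G(F)/T(F)\mid H(g\ct)\leqslant R\},$$
where $T$ is a maximal $F$-torus with Lie algebra $\ct$.

Near a nonzero point of $\ct$, the polynomial $D$ is a unit times the square of the equation of the root arrangement of a proper Levi subalgebra. The log canonical threshold of an arrangement is the minimum, over its flats, of the codimension divided by the number of hyperplanes containing the flat \cite{M}. Here it is at least $2/h'>a$, so the first factor is finite. The second is finite because a generator of $\bigwedge^r\ct$ has a closed orbit and a stabilizer with identity component $T$.

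All the sets and functions involved are semialgebraic. By Denef's evaluation of such integrals \cite{D1}, the measure grows at most polynomially in $R$, and $I(\beta)$ is a finite combination of products of geometric series with ratios exponential in $\beta$. So the set of convergence is nonempty and open. It is an upper interval because $H\gg1$.\quad$\square$

\begin{lemma}\label{volume}
Assume that $\beta_0\leqslant2+a$. Then for every $\varepsilon>0$ and all $R,Q>1$,
$$\vol\{z\in\g\mid J(z)\leqslant R,\ \|z\|\geqslant Q\}\ll R^{1+a/2+\varepsilon}\,Q^{-(aN-r-\kappa)/2}.$$
In particular, $\alpha(K)\leqslant a$.
\end{lemma}

\noindent{\it Proof.} The set is a union of cosets $z+\Lambda$, and it is empty unless $Q\ll R$. The quadratic polynomial $y\mapsto\langle z+y,z+y\rangle$ has a coefficient of size $\gg\|z\|$, so its values have size $\gg\|z\|$ on at least half of $\Lambda$. As $|\langle z,z\rangle|\leqslant\rho(z)^2$, it suffices to consider regular semisimple $z$ with $\|z\|\ll\rho(z)^2$.

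If $H(z)>R^A$, then $\|z\|\ll R$ and $|D(z)|\ll R^{1-2A}$ by \eqref{JDH}. For a suitably large constant $A$, the volume of this part is bounded by any prescribed negative power of $R$, and we discard it.

Write the remaining $z$ as $\pi^{-k}z_0$ with $z_0\in\Omega$. Then
$$Q^{1/2}\ll q^k\leqslant R,\qquad\|z_0\|\ll q^k,\qquad q^{2Nk}|D(z_0)|H(z_0)^2\ll R.$$
So their volume is
\begin{align*}
&\ll\sum_kq^{km}\int_\Omega\Bigl(\frac{R}{q^{2Nk}|D|H^2}\Bigr)^{1+a/2}\Bigl(\frac{q^k}{\|z_0\|}\Bigr)^{\kappa}\Bigl(\frac{R^A}{H}\Bigr)^{\varepsilon}dz_0\\
&=R^{1+a/2+A\varepsilon}\,I(2+a+\varepsilon)\sum_kq^{-k(aN-r-\kappa)}.
\end{align*}
There are $O(1+\log R)$ values of $k$, which gives the estimate. The last assertion follows from Lemma \ref{orbit}.\quad$\square$
\end{nothing*}

\section{\bf Measures on limits of Cartan subalgebras}

\begin{nothing*}
Over $\overline F$, a {\it limit} in a reductive Lie algebra is a point of the closure of the variety of Cartan subalgebras in the Grassmannian. This closure is the variety of reductions of \cite{IM}, \cite{LB}. Limits are abelian subalgebras. We call a limit {\it nilpotent} if all its elements are nilpotent. We recall their structure.

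\begin{lemma}\label{structure}
For every limit $S$ there is a Levi subalgebra $\lv={\mathfrak z}\oplus\lv_1\oplus\cdots\oplus\lv_t$, with center $\mathfrak z$ and simple ideals $\lv_j$, such that $S={\mathfrak z}\oplus S_1\oplus\cdots\oplus S_t$ and each $S_j$ is a nilpotent limit in $\lv_j$.
\end{lemma}

\noindent{\it Proof.} Suppose that $y\in S$ is not nilpotent, and let $\lv$ be the centralizer of its semisimple part. Take a formal curve $S(\tau)$ of limits, generically Cartan, with $S(0)=S$, and a section $y(\tau)\in S(\tau)$ through $y$. The action map $G\times\lv\to\g$ is smooth at $(1,y)$. After conjugating by a curve through $1$, we may therefore assume that $y(\tau)\in\lv$. Since $\ad y(\tau)$ is invertible on $\g/\lv$, we get $S(\tau)\subseteq\lv$. Thus $S$ is the sum of the center of $\lv$ and of limits in its simple ideals. Induction on the rank finishes the proof.\quad$\square$

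\vskip2mm
The semisimple elements of $S$ form $\mathfrak z$, and the nilpotent ones form $S_n:=\bigoplus S_j$. So if $S$ is defined over $F$, then so are $\mathfrak z$, $\lv$ and $S_n$.
\end{nothing*}

\begin{nothing*}
For $g\in G(F)$ and a subspace $W\subseteq\g$, put
$$\delta(g,W):=\|gv\|/\|v\|,\qquad 0\neq v\in{\textstyle\bigwedge^{\dim W}}W.$$

\begin{lemma}\label{stab}
Let $Y$ be a product of Grassmannians of $\g$, and let $c(g,y)=\prod_i\delta(g,W_i)^{t_i}$ for $y=(W_i)\in Y$, where $t_i\in{\mathbb R}$. Let $\mu$ be a finite Borel measure on $Y$ such that
\begin{equation}\label{conformal}
\mu(gE)=\int_Ec(g,y)\,d\mu(y)
\end{equation}
for all $g\in G(F)$ and all Borel sets $E$. Let $\n_y$ be the Lie algebra of the stabilizer $G_y$ of $y$ in $G(F)$. Then for $\mu$-almost every $y$,
$$\sup_{g\in G(F)}c(g,y)\,\delta(g,\n_y)<\infty.$$
\end{lemma}

\noindent{\it Proof.} The $G(F)$-orbits in $Y$ are locally closed \cite{BZ}. Hence the orbit space is countably separated, and $\mu$ disintegrates into probability measures on orbits. By uniqueness of conditional measures, almost all of them satisfy \eqref{conformal} for $g$ in a countable dense subgroup, and then for all $g$ by continuity. So we may assume that $\mu$ is a probability measure on the orbit of $y$.

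Take $K=\exp(p^b\Lambda)$ with $b$ large, so that $c(k,\cdot)=1$ for $k\in K$. Put $K'=g^{-1}Kg$ and $K_0=K\cap K'$. The measure $\mu$ is $K$-invariant, the measure $c(g,\cdot)\mu$ is $K'$-invariant, and $c(g,\cdot)$ is constant on $K_0y$. Therefore
$$\mu(Ky)=\frac{[K:K_0]\,\mu(K_0y)}{[G_y\cap K:G_y\cap K_0]},\qquad
\mu(Kgy)=\frac{[K':K_0]\,c(g,y)\,\mu(K_0y)}{[G_y\cap K':G_y\cap K_0]}.$$
We have $[K:K_0]=[K':K_0]$ by unimodularity. The logarithm identifies $G_y\cap K$ and $G_y\cap K'$ with $\n_y\cap p^b\Lambda$ and $\n_y\cap p^bg^{-1}\Lambda$, and it preserves the indices above. It follows that
$$c(g,y)\,\delta(g,\n_y)\,\mu(Ky)=\mu(Kgy)\leqslant1.$$
Finally, $\mu(Ky)>0$ since countably many translates of $Ky$ cover the orbit.\quad$\square$
\end{nothing*}

\begin{nothing*}\label{weights}
Let $(x,\eta,f)$ be an ${\mathfrak{sl}}_2$-triple in a reductive Lie algebra $\lv$, and let $\lv=\bigoplus\lv(i)$ be the grading by the eigenvalues of $\ad\eta$. For a subspace $W$, let $\gr W=\bigoplus\gr_iW$ be the span of the components of {\it lowest} weight of its elements, and put
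$$\wt W:=\sum_ii\dim\gr_iW.$$
The centralizer $\lv_x$ has nonnegative weights, and $\wt\lv_x=\dim[\lv,x]$.

Let $S$ be a limit in $\lv$ containing $x$, and let $\ell\subseteq S$ be a line or zero. Let $L_i$ be the codimension in $\lv_x(i)$ of
$$\{y\in\lv_x(i)\mid[y,\gr S]\subseteq\gr S,\ [y,\gr\ell]=0\}.$$
We shall use the four numbers
$$\Sigma:=\wt S,\qquad w:=\wt\ell,\qquad d:=\dim[\lv,x],\qquad L:=\sum_{i>0}iL_i.$$

\begin{lemma}\label{key}
Assume that $\beta_0>-\infty$. Then there are a limit $S\subset\g$ with $S_n\neq0$ and a line $\ell\subseteq S$ such that, for almost all $x\in S_n$,
\begin{equation}\label{ineq}
(\beta_0-1)\Sigma+\kappa w+L\leqslant d-2\dim S_n.
\end{equation}
Here the numbers are computed in the Levi subalgebra $\lv$ of Lemma {\rm\ref{structure}}.
\end{lemma}

\noindent{\it Proof.} By Lemma \ref{open}, $I(\beta)\to\infty$ as $\beta$ decreases to $\beta_0$. Push the probability measures $I(\beta)^{-1}H^{-\beta}\|z\|^{-\kappa}d\nu$ forward by $z\mapsto(\g_z,Fz)$, and let $\mu_0$ be a weak limit. It is carried by pairs $(S,\ell)$ consisting of a limit and a line in it. Since $\nu$ is invariant, $\mu_0$ satisfies \eqref{conformal} with $c=\delta(g,S)^{-\beta_0}\delta(g,\ell)^{-\kappa}$.

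The compact open sets $\{H(S)\leqslant R\}$ have $\mu_0$-measure zero by Lemma \ref{open}. So almost no $S$ is a Cartan subalgebra, that is, $S_n\neq0$ almost everywhere. Restrict $\mu_0$ to an invariant set of positive measure on which $e:=\dim S_n$ is constant.

The lattice $\Lambda\cap S_n$ defines a probability measure on ${\mathbb P}(S_n)$. For these measures, the Jacobian of $g\colon{\mathbb P}(S_n)\to{\mathbb P}(gS_n)$ at $Fx$ is $\delta(g,S_n)\delta(g,Fx)^{-e}$. We thus get a finite measure on triples $y=(S,\ell,Fx)$ satisfying \eqref{conformal} with
$$c(g,y)=\delta(g,S)^{-\beta_0}\,\delta(g,\ell)^{-\kappa}\,\delta(g,S_n)\,\delta(g,Fx)^{-e}.$$

Let $y$ satisfy the conclusion of Lemma \ref{stab}. Include $x$ in an ${\mathfrak{sl}}_2$-triple of $\lv$ over $F$, with cocharacter $\lambda$. For every subspace $W\subseteq\lv$ we have $\delta(\lambda(\pi^k),W)\asymp q^{-k\wt W}$ as $k\to+\infty$. The algebra $\n_y$ normalizes $\mathfrak z$ and $Fx$, so $\n_y\subseteq\lv_x+F\eta$. Since $\wt S_n=\Sigma$ and $\wt Fx=2$, Lemma \ref{stab} gives
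$$(\beta_0-1)\Sigma+\kappa w+2e\leqslant\wt\n_y.$$
Now $\gr\n_y$ normalizes $\gr S$ and the line $\gr\ell$, so its elements of positive weight kill $\gr\ell$. Hence $\wt\n_y\leqslant d-L$. Fubini's theorem completes the proof.\quad$\square$
\end{nothing*}

\section{\bf Nilpotent limits in algebras of small rank}

\begin{nothing*}
In this section $\g$ is a simple Lie algebra of rank $r$ over $\overline F$, $S$ is a nilpotent limit in $\g$, and $\ell\subseteq S$ is a line or zero. The element $x\in S$ is in general position, and the notation is that of \ref{weights}. We prove the following.

\begin{lemma}\label{cases}\
\begin{enumerate}
\item[\rm(i)] The inequality $b\Sigma+L\geqslant d-2r$ holds with $b=5/4$ if $r\leqslant3$, with $b=4/3$ in type ${\sf D}_4$, and with $b=9/7$ in types ${\sf A}_4$, ${\sf A}_5$, ${\sf A}_6$.
\item[\rm(ii)] In type ${\sf B}_4$, if $\ell\neq0$, then $47\Sigma+12w+37L\geqslant37(d-8)$.
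\end{enumerate}
\end{lemma}

For nilpotent orbits and their partitions we refer to \cite{CM}. If $x$ is regular, then $S=\g_x$ and $\Sigma=d$, so we omit this case.
\end{nothing*}

\begin{nothing*}\label{facts}
We begin with five observations.

(a) A dense subset of $S$ lies in the orbit of $x$, so $S\subseteq\g_x\cap[\g,x]=\bigoplus_{i>0}\g_x(i)$. Thus $\gr S$ is an $r$-dimensional abelian subalgebra of $\g_x$ with positive weights, and it contains $x$. In particular $\Sigma\geqslant r+1$.

(b) The form $\langle f,[y,y']\rangle$ on $\g_x(1)$ is symplectic, and $\gr_1S$ is isotropic.

(c) In the natural representation of a classical algebra, $S$ and $\gr S$ are closed under products of three elements, because Cartan subalgebras are. In type $\sf A$ they are closed under products of two: $S+\overline F\cdot1$ is an algebra, and products of commuting nilpotent matrices have trace zero.

(d) If $\gr\ell=\overline Fx$, then $\gr_1S=0$ and $\gr_2S=\overline Fx$. Indeed, $\ell$ is then spanned by an element of $x+\g(\geqslant3)$. This element is conjugate to $x$ under $\exp\g(>0)$, so the filtration $\g(\geqslant i)$ is the canonical filtration attached to $\ell$. Hence the subspace $\ell+\g(\geqslant3)$ does not depend on $x$. It contains a general element of $S$, so it contains $S$.

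(e) Let $x$ be subregular in ${\sf G}_2$, or have partition $(3^2,1^k)$ in an orthogonal algebra. The positive part of the grading is a Heisenberg algebra $\g(2)\oplus\g(4)$ with $\dim\g(4)=1$, and $\g_x(2)$ is the orthogonal of $x$ for the bracket. If $\g(4)\subseteq\gr S$, then $\Sigma=2r+2$. Otherwise $\Sigma=2r$ and $L\geqslant2(r-1)$.
\end{nothing*}

\begin{nothing*}{\it Cases $r\leqslant3$ and ${\sf D}_4$.}
By (a) we may assume that $d-2r>b(r+1)$. Observation (e) settles the subregular orbit of ${\sf G}_2$, the orbit $(3^2,1)$ of ${\sf B}_3$ and the orbit $(3^2,1^2)$ of ${\sf D}_4$, where $d-2r=6$, $8$ and $10$. The other orbits are listed below; exponents denote multiplicities. The last column follows from (a), (b) and, for $(4,2)$ and $(5,3)$, from $x^3\in\gr_6S$.
$$
\begin{array}{c|c|c|c|c}
\text{type}&x&d-2r&\text{positive weights of }\g_x&\Sigma\geqslant\\ \hline
{\sf G}_2&\widetilde A_1&4&2,3^2&5\\
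{\sf B}_3&(3,2^2)&6&1^2,2^2,3^2&5\\
{\sf B}_3&(5,1^2)&10&2,4^2,6&10\\
{\sf C}_3&(2^3)&6&2^6&6\\
{\sf C}_3&(3^2)&8&2,4^3&10\\
{\sf C}_3&(4,1^2)&8&2,3^2,6&8\\
{\sf C}_3&(4,2)&10&2^3,4,6&10\\
{\sf D}_4&(3,2^2,1)&8&1^4,2^3,3^2&6\\
{\sf D}_4&(5,1^3),\ (4^2)&12&2,4^3,6&14\\
{\sf D}_4&(5,3)&14&2^3,4,6^2&12
\end{array}
$$
In each row $b\Sigma\geqslant d-2r$.
\end{nothing*}

\begin{nothing*}{\it Cases ${\sf A}_4$, ${\sf A}_5$, ${\sf A}_6$.}
Write $V_i$ for a Jordan block of size $i$, $m_i$ for its multiplicity in $x$, and $k$ for the largest size. The space $\Hom(V_i,V_j)$ of maps commuting with $x$ has a basis of weights $|i-j|,|i-j|+2,\dots,i+j-2$. Multiplication by $x$ sends each basis vector to the next and kills the last.

Let $u$ be the dimension of $\{y\in\gr_1S\mid xy=0\}$. This space lies in the part of $\g_x(1)$ joining blocks of sizes $1$ and $2$, so $u\leqslant\min(m_1m_2,r-1)$ by (b). By (c) we have $\dim\gr_3S\geqslant\dim\gr_1S-u$ and $x^j\in\gr_{2j}S$. Hence
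\begin{equation}\label{typeA}
\Sigma\geqslant2r+(k-1)(k-2)-u.
\end{equation}
By (a) we need only consider $d-2r>9(r+1)/7$. Here are these orbits, each with its value of $d-2r$ followed by the lower bound for $\Sigma$ given by \eqref{typeA}:
$$
\begin{array}{c|llll}
{\sf A}_4&(3,2)\colon8,10&(4,1)\colon10,14\\ \hline
{\sf A}_5&(2^3)\colon8,10&(3,1^3)\colon8,12&(3,2,1)\colon12,11&(3^2)\colon14,12\\
&(4,1^2)\colon14,16&(4,2)\colon16,16&(5,1)\colon18,22\\ \hline
{\sf A}_6&(2^3,1)^*\colon12,9&(3,1^4)\colon10,14&(3,2,1^2)^*\colon16,12&(3,2^2)\colon18,14\\
&(3^2,1)^*\colon20,14&(4,1^3)\colon18,18&(4,2,1)^*\colon22,17&(4,3)^*\colon24,18\\
&(5,1^2)\colon24,24&(5,2)\colon26,24&(6,1)\colon28,32
\end{array}
$$
We get $9\Sigma/7\geqslant d-2r$ except in the five starred cases. For $(3^2,1)$ it suffices to show that $\Sigma\geqslant16$. In the other four it suffices to show that $\Sigma$ exceeds the listed bound or that $L\geqslant1$.

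If equality holds in \eqref{typeA}, then $\gr_3S=x\gr_1S$, and the part of $\gr S$ of weight $\geqslant4$ is spanned by powers of $x$. For $(4,3)$, multiplication by $x^2$ is injective on $\g_x(1)$ and multiplication by $x$ is injective on $\g_x(2)$. So equality would give $\dim S=3$. For $(4,2,1)$, we have $\dim\gr_1S\leqslant1$ and $x\g_x(1)=0$, and multiplication by $x$ has a one-dimensional kernel on $\g_x(2)$. So equality would give $\dim S\leqslant5$. Both contradict $r=6$.

For $(3^2,1)$ all weights are even. If $\Sigma=14$, then $\dim\gr_2S=5$ and $x\gr_2S=\overline Fx^2$. This forces
$$\gr_2S=\overline Fx\oplus\Hom(V_1,V_3^2)\oplus\Hom(V_3^2,V_1),$$
which is not abelian.

For $(2^3,1)$ we have $\g_x(1)=U\oplus U^*$ and $\g_x(2)=U\otimes U^*$, where $\dim U=3$ and $x$ is the identity of $U$. Suppose that $\Sigma=9$ and $L=0$. Then $\dim\gr_1S=\dim\gr_2S=3$. But bracketing a nonzero element of $\gr_1S$ with $U$ or $U^*$ puts into $\gr_2S$ a three-dimensional space of tensors of rank $\leqslant1$, in addition to $x$.

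For $(3,2,1^2)$, suppose that $u=2$ and $L=0$. Let $P\subseteq\gr_1S$ be the plane killed by $x$. Bracketing $P$ with the injection $V_2\to V_3$ and the surjection $V_3\to V_2$ gives at least two independent elements of $\gr_2S$ joining $V_1^2$ and $V_3$. Bracketing $P$ with the maps between $V_1^2$ and $V_2$ gives $x|_{V_2}$. Together with $P$, $x$ and $x^2$, these span a space of dimension $\geqslant7$, a contradiction.

This proves Lemma \ref{cases}(i).
\end{nothing*}

\begin{nothing*}{\it Case ${\sf B}_4$, all orbits but one.}
If $d\leqslant14$, then $\Sigma\geqslant5$ suffices. We go through the other orbits, leaving $(3,2^2,1^2)$ to \ref{last}. Each time we give the number $37(d-8)$ that $47\Sigma+12w+37L$ must reach.

$(2^4,1)$: $296$. Here $\g(2)=\bigwedge^2\g(1)$ and the bracket is the exterior product. So $\dim\gr_1S\leqslant1$ and $\Sigma\geqslant7$.

$(3^2,1^3)$: $518$. We use (e). If $\Sigma=8$, then $L\geqslant6$. If $\Sigma=10$ and $w=2$, then $\gr\ell\neq\overline Fx$ by (d), so $L\geqslant2$. If $\Sigma=10$ and $w=4$, then $47\Sigma+12w=518$.

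$(3^3)$: $592$. Here $\g_x(2)$ and $\g_x(4)$ are the symmetric and skew-symmetric $3\times3$ matrices, $x$ is the identity, and the bracket is the commutator. Thus $\dim\gr_2S\leqslant3$, and $\ad y\colon\g_x(2)\to\g_x(4)$ has rank $\geqslant2$ for nonscalar $y$. Put $t=\dim\gr_4S\geqslant1$, so that $\Sigma=8+2t$. The case $t=3$ is clear. If $t\leqslant2$ and $w=2$, then $L\geqslant4$ by (d). If $w=4$, then either $\Sigma=12$, or $\Sigma=10$ and $L\geqslant2$; these give at least $612$ and $592$.

$(5,1^4)$, $(4^2,1)$, $(7,1^2)$: $592$, $666$, $814$. The positive weights of $\g_x$ are $(2,4^4,6)$, $(2,3^2,4^3,6)$, $(2,6^3,10)$. As $x^3\in\gr S$, we get $\Sigma\geqslant16$, $14$, $20$, and $w\geqslant2$.

$(5,2^2)$: $666$. The positive weights are $2^2,3^2,5^2,6$. Since $x^3\in\gr S$, we have $\Sigma\geqslant13$. If $\Sigma=13$, then $\gr S$ contains $x|_{V_2^2}$ and a nonzero element of weight $3$, and these do not commute. So $\Sigma\geqslant14$, and $w\geqslant2$.

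$(5,3,1)$: $740$. The positive weights are $2^4,4^2,6^2$. We may assume that $\Sigma<16$. Then $\gr_6S=\overline Fx^3$, and $(\Sigma,\dim\gr_2S)$ is $(14,2)$ or $(12,3)$. Since $x^2\gr_2S\subseteq\gr_6S$, we have $\gr_2S\subseteq\overline Fx\oplus P$, where $P$ is the plane $\g_x(2)\cap{\mathfrak{so}}(V_3\oplus V_1)$. Identify $\g_x(4)$ with the maps $V_3\oplus V_1\to V_5$ of weight $4$. Its bracket with $P$ is composition up to sign, and is a perfect pairing into the line of maps $V_3\to V_5$ of weight $6$. Hence $L\geqslant4(\dim\gr_2S-1)$, which suffices.
\end{nothing*}

\begin{nothing*}\label{last}{\it Case ${\sf B}_4$, the orbit $(3,2^2,1^2)$.}
Here $d=20$. Write $\g=\bigwedge^2V$, and let $\overline Fe$, $U$, $Z$ be the subspaces of $V$ of weights $2$, $1$, $0$. Then $\dim U=2$, $\dim Z=3$, and
$$x=e\wedge z_0+\varpi,\qquad(z_0,z_0)=1,\qquad0\neq\varpi\in{\textstyle\bigwedge^2}U.$$
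Define $\omega$ by $u\wedge u'=\omega(u,u')\varpi$, and $u^\flat$ of weight $-1$ by $(u^\flat,u')=\omega(u,u')$. We identify $U\otimes Z$ with $\g_x(1)$ by $u\otimes z\mapsto u\wedge z+(z,z_0)\,e\wedge u^\flat$. Wedging with $e$ identifies $Z$ with $\g_x(2)/\overline Fx$, and $U$ with $\g_x(3)$. The brackets are
\begin{gather*}
[u\otimes z,u'\otimes z']\equiv\omega(u,u')\,z\circ z'\pmod x,\qquad[u\otimes z,z']=(z,z')u,\\
z\circ z':=(z,z_0)z'+(z',z_0)z+(z,z')z_0.
\end{gather*}
Separating the cases $(z,z_0)\neq0$ and $(z,z_0)=0$, one sees that
\begin{equation}\label{rank2}
z'\mapsto z\circ z'\ \text{ has rank $\geqslant2$ for every }z\neq0.
\end{equation}

Let $d_1,d_2,d_3$ be the dimensions of $\gr_1S$, $\gr_2S/\overline Fx$, $\gr_3S$. Their sum is $3$, and $\Sigma=8-d_1+d_3$. We have to prove that
$$37(L_1+2L_2)+12w\geqslant68+47(d_1-d_3).$$
The bracket formulas give $L_1\geqslant d_2(2-d_3)$. By \eqref{rank2} and (d), we also have $L_1\geqslant2$ if $d_2=0$, and if $w\leqslant2$. These bounds settle all triples $(d_1,d_2,d_3)$ with $d_1\leqslant1$. Three triples remain.

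For $(3,0,0)$, the space $\gr_1S$ is not contained in any $U\otimes z$. So $L_2\geqslant2$ and $L\geqslant6$, as required.

For $(2,0,1)$ we need $L\geqslant3$, which is clear if $L_2\geqslant1$. If $L_2=0$, then $\gr_1S=u\otimes Z_1$, where $u$ spans $\gr_3S$ and $\dim Z_1=2$. By \eqref{rank2}, no $z'\neq0$ satisfies $Z_1\circ z'=0$. So $L_1\geqslant3$.

For $(2,1,0)$ we have $L_1\geqslant2$ and $L_2\geqslant1$. This suffices if $w=2$ or $L_2\geqslant2$. Otherwise $\gr_1S=U\otimes z$, and $\gr\ell$ is spanned by some $u\otimes z$. Complete $u$ to a basis $u,u'$ of $U$. For $u\otimes z_1+u'\otimes z_2$, commuting with $\gr\ell$ imposes at least two conditions on $z_2$, and commuting with $\gr_2S$ imposes one on $z_1$. So $L_1\geqslant3$ and $L\geqslant5$, as required.

This completes the proof of Lemma \ref{cases}.\quad$\square$
\end{nothing*}

\section{\bf Proofs of Theorems \ref{main} and \ref{B4}}

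\begin{nothing*}
We return to the Lie algebra $\g$ over $F$.

\begin{lemma}\label{upper}
We have $\beta_0\leqslant2+a$ in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $h\leqslant7$, $\ 2/h\leqslant a<\sigma$, $\ \kappa=0$;
\item[\rm(ii)] $\g$ is of type ${\sf B}_4$, $\ a=10/37$, $\ \kappa=12/37$.
\end{enumerate}
\end{lemma}

\noindent{\it Proof.} Conditions \eqref{param} hold: in (i) by \eqref{hprime}, and in (ii) because $a<1/3$ and $\kappa=16a-4$. Suppose that $\beta_0>2+a$. Take $S$ and $\ell$ as in Lemma \ref{key}, and choose $x$ satisfying \eqref{ineq} whose component in each $S_j$ is in general position. Note that $\Sigma>0$ and $w\geqslant0$.

In case (ii) with $\lv=\g$, we have $\beta_0-1>47/37$, and \eqref{ineq} contradicts Lemma \ref{cases}(ii).

In all other cases, Lemma \ref{cases}(i) applies to each $\lv_j$ with a constant $b<\beta_0-1$. Indeed, in (i) we have $\beta_0-1>1+2/h\geqslant9/7$, and a factor ${\sf D}_4$ occurs only when $h=6$. In (ii) the factors have rank $\leqslant3$, and $47/37>5/4$. Add these inequalities, taken with $\ell=0$. Since replacing $\ell$ by $0$ can only decrease $L$, the sum contradicts \eqref{ineq}.\quad$\square$
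\end{nothing*}

\begin{nothing*}
The lower bounds come from the growth of balls in the building, as in \cite[\S8]{LL}.

\begin{lemma}\label{lower}
Let $\lambda$ be a cocharacter of $G$ over $F$ with grading $\g=\bigoplus_{|i|\leqslant2}\g_i$, and put $n_i=\dim\g_i$. Then $\alpha(K)\geqslant n_1/(m+n_2)$.
\end{lemma}

\noindent{\it Proof.} Choose $\Lambda=\bigoplus\Lambda_i$ graded, and $K$ preserving $\Lambda$. For $k\geqslant1$, put $M_j=\bigoplus_i\pi^{(j-i)k}\Lambda_i$. If $z\in M_{-2}$, then $[z,M_1]\subseteq M_{-1}$, so
$$J(z)\leqslant[\Lambda:\Lambda\cap M_1]\,[M_{-1}:\Lambda\cap M_{-1}]=q^{2k(n_0+2n_1+3n_2)}=q^{2k(m+n_2)}.$$
The same bound holds on $K\cdot M_{-2}$.

As $G$ has an anisotropic maximal torus \cite[Theorem 6.21]{PR}, there is a nonempty $K$-stable compact open set $C\subset\Lambda$ of regular elliptic elements. The set of $g\in G(F)$ with $gC\cap C\neq\varnothing$ is compact. Put $g_k=\lambda(\pi^{-k})$. The $K$-translates of $\pi^{-2k}g_kC\subseteq M_{-2}$, indexed by $K/(K\cap g_kKg_k^{-1})$, therefore overlap with bounded multiplicity. Their number is $\asymp q^{k(n_1+2n_2)}$, and each has volume $\asymp q^{2km}$. Hence
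$$\int_\g J(z)^{-1-s/2}dz\gg q^{k(n_1-s(m+n_2))}$$
for all $k$, and Lemma \ref{orbit} applies.\quad$\square$
\end{nothing*}

\begin{nothing*}{\it Proof of Theorem {\rm\ref{main}}.}
Part (i) follows from \eqref{LL} and Lemmas \ref{upper}(i) and \ref{volume} with $a=2/h$.

For (ii) we apply Lemma \ref{lower}. In types ${\sf A}_{n-1}$ and ${\sf C}_r$, a parabolic subalgebra with abelian nilradical of maximal dimension gives
$$\alpha(K)\geqslant\frac{\lfloor n^2/4\rfloor}{n^2-1}>\frac2n\quad(n\geqslant8),\qquad
\alpha(K)\geqslant\frac{r+1}{4r+2}>\frac1r\quad(r\geqslant4).$$
In the other types take the coroot of the highest root. Then $n_2=1$ and $n_1=2h^\vee-4$, where $h^\vee$ is the dual Coxeter number. For ${\sf B}_r$ and ${\sf D}_r$ the lower bounds are
$$\frac{4r-6}{2r^2+r+1}>\frac1r\quad(r\geqslant4),\qquad\frac{4r-8}{2r^2-r+1}>\frac1{r-1}\quad(r\geqslant5).$$
For ${\sf F}_4$, ${\sf E}_6$, ${\sf E}_7$, ${\sf E}_8$ they are $14/53$, $20/79$, $32/134$, $56/249$, all greater than $1/6\geqslant2/h$.\quad$\square$
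\end{nothing*}

\begin{nothing*}{\it Proof of Theorem {\rm\ref{B4}}.}
Lemmas \ref{upper}(ii) and \ref{volume} give $\alpha(K)\leqslant10/37$. A nondegenerate quadratic form in nine variables over $F$ has a totally isotropic plane. The corresponding grading has $n_1=10$ and $n_2=1$, so Lemma \ref{lower} gives the opposite inequality.\quad$\square$
\end{nothing*}

\section{\bf Proof of Theorem \ref{arith}}

\begin{nothing*}
Let $G$ now be the simply connected Chevalley group scheme of type $\Phi$, with $h\leqslant7$. The group $G(\Z[1/2])$ has finite congruence kernel \cite[\S9.5]{PR}. By \cite[Theorems 1.1 and 1.4]{AKOV2}, $\alpha_\Phi$ is therefore the abscissa of convergence of $\prod_p\zeta_{G(\Z_p)}(s)$.

By Deligne--Lusztig theory, $G(\Fp)$ has $\gg p^r$ irreducible characters of degree $\ll p^N$. So $\alpha_\Phi\geqslant\sigma$.

Fix $s>\sigma$. Every factor of the product converges by Theorem \ref{main}. It remains to find $\varepsilon>0$ such that, for all large $p$,
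\begin{equation}\label{goal}
\zeta_{G(\Z_p)}(s)-1\ll p^{-1-\varepsilon}.
\end{equation}
From now on $p$ is large, implied constants do not depend on $p$, and $\Lambda$ is the Chevalley lattice.

\begin{lemma}\label{uniform}
Put $\varepsilon=(s-\sigma)/2$. Over ${\mathbb Q}_p$ and over $\Fp((t))$ we have, for every $l\geqslant1$,
$$\int_{\|z\|\geqslant p^l}J(z)^{-1-s/2}dz\ll p^{-l/2-\varepsilon}.$$
\end{lemma}

\noindent{\it Proof.} By Hironaka's theorem, $\g$ has a smooth projective compactification over $\mathbb Q$, with simple normal crossings boundary $\bigcup E_i$, on which $1$ and the minors of $\ad z$ generate an invertible fractional ideal, and so do $1$ and the coordinates of $z$. If $y_i$ is a local equation of $E_i$, then up to units
$$|dz|=\prod|y_i|^{-A_i-1}|dy|,\qquad J=\prod|y_i|^{-B_i},\qquad\max(1,\|z\|)=\prod|y_i|^{-C_i},$$
where $B_i\geqslant C_i\geqslant1$. Apply Lemmas \ref{upper}(i) and \ref{volume} over a local field where $E_i$ has a rational point lying on no other component. Letting $a$ tend to $\sigma$, so that $aN-r\to1$, we get
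$$A_i\leqslant(1+\sigma/2)B_i-C_i/2.$$

For large $p$ the compactification has good reduction, and we integrate over residue discs as in \cite{D2}. The stratum defined by a set $\mathcal I\neq\varnothing$ of components has $\ll p^{m-|\mathcal I|}$ points over $\Fp$. Its contribution is therefore
$$\ll\sum p^{\sum_ik_i(A_i-(1+s/2)B_i)}\leqslant\sum p^{-\sum_ik_i(C_i/2+\varepsilon)}\ll p^{-l/2-\varepsilon},$$
where the sums run over positive integers $(k_i)_{i\in\mathcal I}$ with $\sum k_iC_i\geqslant l$.\quad$\square$
\end{nothing*}

\begin{nothing*}
We next compare characters with coadjoint orbits by Clifford theory; similar inductions appear in \cite{AKOV2} and \cite{Ha}. Let $E$ be a linear algebraic $\Fp$-group of bounded complexity, that is, defined by boundedly many equations of bounded degree in a general linear group of bounded size. The groups constructed from it below again have bounded complexity. So for large $p$ they are smooth, have boundedly many components and admit Levi decompositions, and their unipotent subgroups are exponentials of their Lie algebras. Characters, orbits and indices refer to groups of $\Fp$-points.

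Let $U$ be a normal unipotent subgroup of $E$, let $u\in({\rm Lie}\,U)^*$, and let $\chi_u$ be its Kirillov character. Let $\mathcal A(E,U,u)$ be the sum of $\chi(1)^{-s}$ over the irreducible characters of $E$ above $\chi_u$. Let $\mathcal B(E,U,u)$ be the sum of $|\mathcal O|^{-s/2}$ over the coadjoint orbits of $E$ containing an extension of $u$.

\begin{lemma}\label{clifford}
$\mathcal A(E,U,u)\ll\mathcal B(E,U,u)$.
\end{lemma}

\noindent{\it Proof.} We use induction on $\dim E/U$. Passing to the identity component changes both sides by bounded factors, so let $E$ be connected. The inertia group of $\chi_u$ is $E':=E_uU$.

Suppose that $E'\neq E$, and put $n=[E:E']\asymp p^{\dim E/E'}$. Clifford theory gives $\mathcal A(E,U,u)=n^{-s}\mathcal A(E',U,u)$. In each orbit $\mathcal O'$ counted by $\mathcal B(E',U,u)$, choose an extension of $u$ and extend it further to ${\rm Lie}\,E$. The resulting $E$-orbits are distinct and have size at most $n\,p^{\dim E/E'}|\mathcal O'|\ll n^2|\mathcal O'|$. Hence $\mathcal B(E,U,u)\gg n^{-s}\mathcal B(E',U,u)$, and induction applies.

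Suppose that the unipotent radical $U'$ of $E$ is larger than $U$. Then both sides are sums of the corresponding quantities for $(E,U',u')$, where $u'$ runs over the extensions of $u$ up to $E$-conjugacy. Again induction applies.

In the remaining case $E=M\ltimes U$, where $M$ is connected reductive and fixes $u$. The Schur multiplier of $M(\Fp)$ has order prime to $p$ \cite{St}, so $\chi_u$ extends to $E$, and $\mathcal A(E,U,u)=\chi_u(1)^{-s}\zeta_{M(\Fp)}(s)$. The stabilizer $U_u$ fixes every pair $(\xi,u)$ with $\xi\in({\rm Lie}\,M)^*$. So distinct $M$-orbits of $\xi$ give distinct $E$-orbits, of size $|M\xi|\,\chi_u(1)^2$. This reduces us to $E=M$.

By Lusztig's classification \cite{Lu}, the characters of $M$ fall into series of bounded size indexed by semisimple classes of the dual group. There are $\ll p^k$ classes whose centralizer $C$ has a given type with $k$-dimensional center. The characters in their series have degree $\gg p^{N_M-N_C}$, where $N_M$ and $N_C$ count positive roots. The smallest Levi subgroup containing $C^\circ$ is dual to a Levi subgroup of $M$ defined over $\Fp$, with $k$-dimensional center and at least $N_C$ positive roots. General elements of the center of its Lie algebra give $\gg p^k$ coadjoint orbits of size $\ll p^{2(N_M-N_C)}$. This proves the inequality for $M$.\quad$\square$
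\end{nothing*}

\begin{nothing*}{\it Proof of \eqref{goal}.}
Let $G^j$ be the $j$th congruence subgroup of $G(\Z_p)$, and put $l=4m+5$. We divide the nontrivial irreducible characters into three sets.

(a) {\it Characters trivial on $G^1$.} We use the series just described. Centralizers with finite center account for boundedly many characters, and the nontrivial ones have degree $\gg p^r$ \cite{LS}. Here $sr>\sigma r=2(r+1)/h\geqslant1$. If the center has dimension $k\geqslant1$, then \eqref{hprime} gives
$$N_C\leqslant(r-k)h'/2\leqslant(r-k)/\sigma,\qquad\text{so}\qquad N-N_C\geqslant(k+1)/\sigma.$$
These series contribute $\ll p^{k-(k+1)s/\sigma}$, and the exponent is less than $-1$.

(b) {\it Characters trivial on $G^l$ but not on $G^1$.} By a theorem of Hadas \cite{Ha}, for fixed $l$ and large $p$ the groups $G(\Z/p^l)$ and $G(\Fp[t]/t^l)$ have the same zeta function. View the latter as the group of $\Fp$-points of an algebraic group $E$, and let $U$ be the kernel of $E\to G$. Then $({\rm Lie}\,E)^*=t^{-l}\Lambda/\Lambda$, the orbit of $z$ has size $\asymp J(z)$, and $z$ is nonzero on ${\rm Lie}\,U$ exactly when $\|z\|\geqslant p^2$. Sum Lemma \ref{clifford} over the $E$-orbits of nonzero $u$. By Lemma \ref{uniform}, these characters contribute
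$$\ll\int_{\|z\|\geqslant p^2}J(z)^{-1-s/2}dz\ll p^{-1-\varepsilon}.$$

(c) {\it Characters nontrivial on $G^l$.} Each lies above an irreducible character $\theta$ of $G^1=\exp(p\Lambda)$ that is nontrivial on $G^l$. Above a given $\theta$ there are $\ll p^m$ characters, all of degree $\geqslant\theta(1)$. By the orbit method, $\theta$ corresponds to the orbit of some $z\in\g/p^{-1}\Lambda$ with $\|z\|>p^l$, and this orbit has size $J(p^2z)$. So these characters contribute
$$\ll p^{2m}\int_{\|z\|\geqslant p^{l-1}}J(z)^{-1-s/2}dz\ll p^{2m-(l-1)/2}=p^{-2}.$$

Together these estimates give \eqref{goal}, and Theorem \ref{arith} follows.\quad$\square$
\end{nothing*}

\end{document}
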